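\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumerate}

\newcommand{\B}{\mathbf{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{uwaga}[tw]{Remark}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}

\title[Full differentiability for the $p$-Laplace equation]{From fractional to full differentiability for~the~inhomogeneous $p$-Laplace equation}
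\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p>3$ and $n\le 3$. We prove that every solution of
\[
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=f,\qquad f\in C^{p-2},
\]
has weak second derivatives, and that they lie locally in the Marcinkiewicz space $L^{\frac{p-1}{p-2},\infty}$. Nothing is assumed about the sign or the zeros of $f$, and for zero Dirichlet data the estimate holds up to the boundary. More generally, a source with $s\in(1,p-2]$ derivatives gives a gradient with $\frac{s+1}{p-1}$ derivatives. All these exponents are optimal. For systems and in higher dimensions we prove the same for an interval of $s>1$, and we reduce the remaining range to a qualitative property of $p$-harmonic maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^n$ be open, $n\ge2$, and let $u\in W^{1,p}(\Omega,\R^N)$ be a weak solution of
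\begin{equation}\label{eq:main}
\dv(|\nabla u|^{p-2}\nabla u)=f\qquad\text{in }\Omega .
\end{equation}
If $f=0$, we call $u$ $p$-harmonic. For $p>2$ the system degenerates at the critical points of $u$, and one asks how many derivatives $\nabla u$ has across them. The following local results are known:
\begin{itemize}
\item $\nabla u\in\cN^{\frac1{p-1},p}$ for $p\ge2$ and $f\in L^{p'}$ (Simon \cite{Sim}),
\item $\nabla u\in W^{1,2}$ for $2\le p<3$ and $f\in W^{1,p'}$ (see \cite{Cel,Sci,Mis}),
\item $\nabla u\in\cN^{\theta,2/\theta}$ with $\frac2p\le\theta<\frac2{p-1}$, for $p\ge3$ and $f\in W^{1,p'}$ (Mi\'skiewicz \cite{Mis}),
\item $\nabla u\in W^{1,q}$ with $q<\frac{p-1}{p-2}$, for $p\ge3$ and a regular source of \emph{strict sign} (Damascelli and Sciunzi \cite{DamSci}; see \cite{MMS} for global estimates and \cite{Sci} for certain vanishing sources).
\end{itemize}
Here $\cN^{\theta,q}$ is the Nikol'ski{\u\i} space of Definition \ref{df:N}. There is also a precise theory of $W^{1,2}$ estimates for the fields $|\nabla u|^{\sigma-1}\nabla u$, see \cite{CiaMaz,BraSan,Kim2}. Such an estimate gives $1/\sigma$ derivatives of $\nabla u$. But for the solution $\frac1{p'}|x_1|^{p'}$, whose source is $f=1$, it holds only if $\sigma>\frac{p-1}2$. This route therefore stops at the order $\frac2{p-1}$, however smooth $f$ is.

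For $p>3$ and a general smooth source we know of no result that passes this order. In particular it seems to have been unknown, even in the plane, whether such solutions have integrable second derivatives. Our main theorem answers this in dimensions two and three, for every $p>3$. Throughout the paper
\begin{equation}\label{eq:exponents}
p>3,\qquad 1<s\le p-2,\qquad \theta=\frac{s+1}{p-1},\qquad 1\le r\le\infty,\qquad sr>n,
\end{equation}
and $W^{s,\infty}$ means $C^{k,\beta}$, where $s=k+\beta$ with $k\in\mathbb N$ and $0<\beta\le1$.

\begin{tw}\label{th:main}
Let $n\le3$, $N=1$, and let $u$ solve \eqref{eq:main} with $f\in W^{s,r}(\Omega)$.
\begin{enumerate}[(a)]
\item If $s<p-2$, then $\nabla u\in\cN_\loc^{\frac{s+1}{p-1},\frac{p-1}{s}}(\Omega)$.
\item If $s=p-2$, then $u\in W^{2,1}_\loc(\Omega)$ and $D^2u\in L_\loc^{\frac{p-1}{p-2},\infty}(\Omega)$. In particular $u\in W^{2,q}_\loc(\Omega)$ for all $q<\frac{p-1}{p-2}$.
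\end{enumerate}
On each $\Omega'\Subset\Omega$ the respective norm is at most
\begin{equation}\label{eq:bound}
C\Big(\|u\|_{W^{1,p}(\Omega)}+\|f\|_{W^{s,r}(\Omega)}^{\frac1{p-1}}\Big).
\end{equation}
\end{tw}

The letters $C,c$ always denote positive constants determined by the domains, the dimensions and the exponents.

\begin{uwaga}
The exponents cannot be improved (Section \ref{sec:sharp}). The integrability $\frac{p-1}{s}$ is optimal already for $f=1$, and the weak space in (b) cannot be replaced by the strong one. If $f$ only lies in $W^{\sigma,\infty}$ for all $\sigma<s$, then $\nabla u$ may fail to have $\theta$ derivatives even in $L^1$. So $p-2$ is exactly the order of smoothness of $f$ at which second derivatives of $u$ appear.
\end{uwaga}

Part (b) has a global form. It also covers the sign-changing eigenfunctions of the $p$-Laplacian.

\begin{tw}\label{th:global}
Let $n\le3$, $N=1$, $p>3$, let $\Omega$ be bounded and smooth, and let $u\in W^{1,p}_0(\Omega)$ solve \eqref{eq:main}. Assume that either
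\begin{enumerate}[(a)]
\item $f\in W^{p-2,\infty}(\Omega)$, or
\item $u$ is bounded and $f=\mu|u|^{\sigma-1}u$ with $\mu\in\R$ and $\sigma\ge p-1$.
\end{enumerate}
Then $u\in W^{2,1}(\Omega)$ and $D^2u\in L^{\frac{p-1}{p-2},\infty}(\Omega)$.
\end{tw}

The order $\frac2{p-1}$ can be passed in every dimension, and for systems too.

\begin{tw}\label{th:systems}
The conclusions of Theorem \ref{th:main} hold for arbitrary $n$ and $N$ if $s<\frac{n+1}{n-1}$. They hold for $N=1$ and $n\ge4$ if $s<\frac n{n-2}$.
\end{tw}

These results come from one principle: a smooth source causes no loss of differentiability beyond what is seen in $p$-harmonic maps and in the function $|x_1|^{p'}$.

\begin{tw}\label{th:transfer}
Let $n,N$ be arbitrary and $1\le q\le\frac{p-1}s$. Assume that
\begin{equation}\label{eq:H}\tag{H}
\nabla v\in W^{\theta,q}_\loc\ \text{ for every $p$-harmonic map $v$ from an open subset of $\R^n$ to $\R^N$.}
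\end{equation}
Then every solution of \eqref{eq:main} with $f\in W^{s,r}(\Omega,\R^N)$ satisfies
\begin{alignat*}{2}
&\nabla u\in\cN^{\theta,q}_\loc&&\quad\text{if }\theta<1,\\
&\nabla u\in W^{1,q}_\loc&&\quad\text{if }\theta=1,\ q<\tfrac{p-1}{p-2},\\
&\nabla u\in W^{1,1}_\loc,\ D^2u\in L^{q,\infty}_\loc&&\quad\text{if }\theta=1,\ q=\tfrac{p-1}{p-2},
\end{alignat*}
with the bound \eqref{eq:bound}.
\end{tw}

\begin{uwaga}
No estimate is required in \eqref{eq:H}. For fixed $n,N,p$ and $1\le q<\frac{p-1}{p-2}$, all solutions with smooth sources therefore lie in $W^{2,q}_\loc$ if and only if all $p$-harmonic maps do. We do not decide whether the latter holds for every $p$ when $n\ge4$ or $N\ge2$. The case $s=1$ is not treated here.
\end{uwaga}

In the scalar case, the instances of \eqref{eq:H} that we use are not new. Manfredi and Weitsman \cite{ManWei} proved that $p$-harmonic functions lie in $W^{2,2}_\loc$ for $p<3+\frac2{n-2}$. Weighted versions for all $p$ are due to Dong, Peng, Zhang and Zhou \cite{DPZZ} and Sarsa \cite{Sar}, and Kim \cite{Kim1} has enlarged these ranges. For $n=3$, $W^{2,2}_\loc$ regularity holds for all $p>2$. This is shown in \cite[Section 5]{Kim2} by an argument on level surfaces, credited there to a manuscript of Jin. As these sources are unrefereed, we include a proof. The idea of combining Bochner's identity with the Gauss--Bonnet theorem on level sets goes back to Stern \cite{Ste}.

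\medskip

The new step is Theorem \ref{th:transfer}. In one variable the equation says that $u'$ is the $(p-1)$-th root of a primitive of $f$. Part (b) of Theorem \ref{th:main} then becomes the theorem of Ghisi and Gobbino \cite{GhiGob} on roots of smooth functions, which extends a lemma of Colombini, Jannelli and Spagnolo \cite{CJS}. In several variables the flux $|\nabla u|^{p-2}\nabla u$ need not be smooth, so that theorem does not apply.

Instead we subdivide the domain into dyadic cubes and stop at cubes on which $\nabla u$ or $f$ stays away from zero. On those, a scale-by-scale form of the argument of Damascelli and Sciunzi gives the optimal estimate. Its constant defines a weight of the cube, and we have to add up these weights. If $f$ is small on a cube, then $u$ is nearly $p$-harmonic and \eqref{eq:H} shows that the subcubes near critical points carry little weight. This use of approximation is in the spirit of \cite{CafPer}; compare also the estimates above the source scale in \cite{Kim1}. If $f$ is nearly a polynomial, the subcubes near its zeros carry little weight. The two facts combine into geometric decay (Lemma \ref{lem:decay}). The decay can be interrupted only where $u$ and $f$ are both very flat, and a packing argument controls these interruptions (Lemma \ref{lem:tree}).

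\section{Function spaces and notation}

We write $\tau_hV=V(\cdot+h)-V$, and $(V)_A$ for the mean of $V$ over $A$.

\begin{df}\label{df:N}
Let $0<\theta\le1$. A function $V\in L^q_\loc(\Omega)$ belongs to $\cN^{\theta,q}_\loc(\Omega)$ if for every $\Omega'\Subset\Omega$ the norm
\[
\|V\|_{L^q(\Omega')}+\sup\big\{|h|^{-\theta}\|\tau_hV\|_{L^q(\Omega')}:\ 0<2|h|<\min(1,\dist(\Omega',\partial\Omega))\big\}
\]
is finite. The space $L^{q,\infty}$ is defined by the condition $\sup_{t>0}t^q|\{|V|>t\}|<\infty$.
\end{df}

For non-integer orders, $W^{\theta,q}$ is the Sobolev--Slobodecki{\u\i} space. We have $\cN_\loc^{\theta',q'}\subseteq W_\loc^{\theta,q}$ whenever $\theta'>\theta$ and $q'\ge q$.

We abbreviate
\[
m=p-1,\qquad m'=\frac{p-1}{p-2},\qquad \kappa=p-2 .
\]
We fix a smooth $\psi\colon[0,\infty)\to[0,1]$ with $\psi=0$ on $[0,\frac12]$ and $\psi'>0$ on $(\frac12,\infty)$.

The classical regularity theory \cite{Uhl,Tol,DiB,KuuMin} provides $\alpha>0$ such that solutions of \eqref{eq:main} with bounded $f$ satisfy
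\begin{equation}\label{eq:holder}
\|\nabla u\|_{C^{0,\alpha}(\Omega')}\le C\big(\|\nabla u\|_{L^1(\Omega)}+\|f\|_{L^\infty(\Omega)}^{1/m}\big)\qquad\text{for }\Omega'\Subset\Omega .
\end{equation}
On the open set $U=\{\nabla u\ne0\}$ the system is nondegenerate. Hence $u\in W^{2,2}_\loc(U)$, and $u$ is smooth in $U$ if $f=0$. On $U$ we put
\begin{equation}\label{eq:notation}
\lambda=|\nabla u|,\qquad \Gamma_{ij}=\lambda^{-2}\langle u_{x_i},u_{x_j}\rangle,\qquad d=|\nabla\lambda|^2,\qquad d_\Gamma=\langle\Gamma\nabla\lambda,\nabla\lambda\rangle .
\end{equation}
Since $0\le\Gamma\le I$, we have $0\le d_\Gamma\le d\le|D^2u|^2$. The next observation lets us work on $U$ only.

\begin{lem}\label{lem:zero}
Let $V$ be continuous in $\Omega$ and of class $W^{1,1}_\loc$ in $\{V\ne0\}$. If $\nabla V$, extended by zero, lies in $L^1_\loc(\Omega)$, then it is the weak gradient of $V$ in $\Omega$.
\end{lem}

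\begin{proof}
The maps $(1-t/|V|)_+V$ vanish near $\{V=0\}$, so they lie in $W^{1,1}_\loc(\Omega)$. As $t\searrow0$ they tend to $V$ uniformly. Their gradients converge a.e.\ to the extended $\nabla V$ and are dominated by $|\nabla V|$.
\end{proof}

Cubes are half-open and parallel to the axes. If $Q$ has side $\ell=\ell(Q)$, then $tQ$ is the concentric cube of side $t\ell$, and $Q^*$ is the interior of $3Q$. We denote by $\cD_j(Q)$ the partition of $Q$ into cubes of side $2^{-j}\ell$. With $k=\lceil s\rceil-1$, set
\[
\|f\|_Q=\sup_{Q^*}|f|+\ell\,(|\nabla f|)_{Q^*},\qquad E(Q)=\min_{\deg\pi\le k}\|f-\pi\|_Q ,
\]
where $\pi$ runs over $\R^N$-valued polynomials. For $P\in\cD_j(Q)$ we have $P^*\subseteq Q^*$ and $\|f\|_P\le2^{j(n-1)}\|f\|_Q$.

By \eqref{eq:exponents}, $W^{s,r}$ embeds into $C^0\cap W^{1,1}$ on a cube. Polynomial approximation in Sobolev spaces \cite{DupSco} and scaling thus give
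\begin{equation}\label{eq:BH}
E(Q)\le C\ell^{s-n/r}[f]_{W^{s,r}(Q^*)},
\end{equation}
where $[f]$ is the seminorm of highest order.

\section{Regularity of $p$-harmonic maps}

In this section we verify \eqref{eq:H} and extract from it the consequence used later.

\begin{lem}\label{lem:weighted}
If $v$ is a $p$-harmonic map, $\tau\ge2$ and $\tau\ge\frac{n-1}nm$, then $|\nabla v|^{\tau/2-1}\nabla v\in W^{1,2}_\loc$.
\end{lem}

\begin{proof}
We use the notation \eqref{eq:notation} for $v$ and put $\beta=\tau-2$. On $U$ the system reads $\Delta v=-\kappa\lambda^{-1}\sum_j\lambda_{x_j}v_{x_j}$, so $|\Delta v|^2=\kappa^2d_\Gamma$. As in \cite{DPZZ,Sar}, consider the field
\[
X=\sum_{\iota=1}^N\big(D^2v^\iota\,\nabla v^\iota-\Delta v^\iota\,\nabla v^\iota\big)=\lambda(I+\kappa\Gamma)\nabla\lambda .
\]
Its divergence is $|D^2v|^2-|\Delta v|^2$, hence
\[
\dv(\lambda^\beta X)=\lambda^\beta\mathcal J,\qquad \mathcal J=|D^2v|^2-\kappa^2d_\Gamma+\beta(d+\kappa d_\Gamma).
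\]
Let $T^\iota$ be the trace-free part of $D^2v^\iota$. Its operator norm is at most $(\frac{n-1}n)^{1/2}|T^\iota|$, and $\lambda^{-1}\sum_\iota T^\iota\nabla v^\iota=\nabla\lambda+\frac\kappa n\Gamma\nabla\lambda$. Therefore
\[
|D^2v|^2=\frac{|\Delta v|^2}n+|T|^2\ge\frac{\kappa^2}nd_\Gamma+\frac n{n-1}d+\frac{2\kappa}nd_\Gamma .
\]
Since $\beta\ge\frac{n-1}n\kappa-\frac{n+1}n$, we get
\[
\mathcal J\ge\frac d{n(n-1)}+\frac{n-1}n\kappa(d-d_\Gamma),
\qquad\text{and so}\qquad |D^2v|^2\le\mathcal J+\kappa^2d\le C\mathcal J .
\]
Test the identity with $\eta^2\psi(\lambda/t)$, where $\eta$ is a cut-off function. The term containing $\psi'$ has the good sign because $\langle X,\nabla\lambda\rangle\ge0$. As $|X|\le C\lambda|D^2v|$, Young's inequality gives
\[
\int\eta^2\psi(\lambda/t)\lambda^\beta|D^2v|^2\le C\int|\nabla\eta|^2\lambda^{\beta+2}.
\]
Now let $t\searrow0$ and use Lemma \ref{lem:zero}.
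\end{proof}

\begin{lem}[cf.\ {\cite[Section 5]{Kim2}}]\label{lem:3D}
If $n\le3$ and $N=1$, every $p$-harmonic function $v$ lies in $W^{2,2}_\loc$.
\end{lem}

\begin{proof}
After adding a variable if necessary and rescaling, we may assume that $n=3$ and $\B_3\Subset\Omega$. Let $w=v_\varepsilon$ minimize $\int_{\B_3}(\varepsilon^2+|\nabla w|^2)^{p/2}$ in $v+W_0^{1,p}(\B_3)$. These functions are smooth and converge to $v$ weakly in $W^{1,p}(\B_3)$, see \cite[Section 3]{Mis}.

On $U=\{\nabla w\ne0\}$ let $\lambda=|\nabla w|$ and $\nu=\nabla w/\lambda$. Split $D^2w$ into the entry $h=\langle D^2w\,\nu,\nu\rangle$, the mixed part $z=D^2w\,\nu-h\nu$, and the $2\times2$ block $H$ acting on $\nu^\perp$. The equation for $w$ says that
\[
\tr H=-(1+\kappa_\varepsilon)h,\qquad \kappa_\varepsilon=\frac{\kappa\lambda^2}{\varepsilon^2+\lambda^2}\in[0,\kappa].
\]
The Gauss curvature of the level surfaces is $K=\lambda^{-2}\det H$. Put
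\[
Y=D^2w\,\nu-\Delta w\,\nu=z+(1+\kappa_\varepsilon)h\nu,\qquad e=\langle Y,\nabla\lambda\rangle=|z|^2+(1+\kappa_\varepsilon)h^2 .
\]
We have $\dv(\lambda Y)=|D^2w|^2-(\Delta w)^2=2e-2\det H$ and $|H|^2=(\tr H)^2-2\det H$. Consequently
\begin{equation}\label{eq:3D-pointwise}
\lambda\dv Y=e-2\det H,\qquad |D^2w|^2\le pe-2\det H .
\end{equation}
For $0\le\zeta\in C_c^\infty(\B_3)$, integration by parts and $e\ge0$ give
\begin{equation}\label{eq:3D-parts}
\int_U\zeta\,\psi(\lambda/t)\dv Y\le C\int_U|\nabla\zeta||D^2w| .
\end{equation}
Where $\lambda$ is so small that $\kappa_\varepsilon\le\frac12$, we have $2\det H\le\frac12(\tr H)^2\le\frac34e$, and then $|D^2w|^2/\lambda\le4p\dv Y$ by \eqref{eq:3D-pointwise}. On the rest of $U$ both sides are bounded on compact subsets of $\B_3$. So \eqref{eq:3D-parts} shows that $\zeta|D^2w|^2/\lambda\in L^1(U)$ for fixed $\varepsilon$. The same then holds for $\zeta\dv Y$ and $\zeta\lambda K$. Letting $t\searrow0$ and using \eqref{eq:3D-pointwise} again, we obtain
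\begin{equation}\label{eq:3D-K}
\int_U\zeta\frac{|D^2w|^2}\lambda\le C\int_U|\nabla\zeta||D^2w|+2(p-1)\int_U\zeta\lambda K ,
\end{equation}
with $C$ independent of $\varepsilon$.

Let $\Sigma$ be a regular level surface of $w$, with second fundamental form $A$. It has no compact component, since by the maximum principle $w$ would be constant in the enclosed region. For a.e.\ $\rho\in(1,2)$ it meets $\partial\B_\rho$ transversally. Each component of $\Sigma_\rho=\Sigma\cap\overline{\B}_\rho$ then has nonempty boundary, so the Euler characteristic of $\Sigma_\rho$ is at most the number of boundary curves. By Fenchel's theorem each of these curves has total curvature at least $2\pi$. If $\mathbf k$ is their curvature vector in $\R^3$, the Gauss--Bonnet theorem yields
\[
\int_{\Sigma_\rho}K\le2\int_{\partial\Sigma_\rho}|\mathbf k| .
\]
The vector $\mathbf k$ lies in the plane spanned by $\nu$ and $x/|x|$. Its scalar products with these two vectors are bounded by $|A|$ and $1$, and the sine of the angle between them is $\big|\nabla_\Sigma|x|\big|$. Thus $|\mathbf k|\cdot\big|\nabla_\Sigma|x|\big|\le|A|+1$.

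Take $\zeta=\eta^2$, where $\eta$ is radial, nonincreasing, equal to $1$ on $\B_1$ and supported in $\B_2$. Multiply the last display by $-\zeta'(\rho)$ and integrate in $\rho$. The coarea formula on $\Sigma$ gives $\int_\Sigma\zeta K\le2\int_\Sigma|\nabla\zeta|(|A|+1)$. By Sard's theorem we can integrate this over the levels of $w$. Since $\lambda|A|\le|D^2w|$, the result is
\[
\int_U\zeta\lambda K\le2\int_U|\nabla\zeta|\,(|D^2w|+\lambda).
\]
Together with \eqref{eq:3D-K} and Young's inequality, this gives $\int_{U\cap\B_1}|D^2w|^2/\lambda\le C\int_{\B_2}\lambda$.

By Lemma \ref{lem:zero} the fields $|\nabla v_\varepsilon|^{-1/2}\nabla v_\varepsilon$ are bounded in $W^{1,2}(\B_1)$. Along a subsequence they converge a.e., so $\nabla v_\varepsilon$ converges a.e., necessarily to $\nabla v$. Hence $|\nabla v|^{-1/2}\nabla v\in W^{1,2}(\B_1)$. As $\nabla v$ is bounded, $\nabla v\in W^{1,2}(\B_1)$.
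\end{proof}

The local theorems now follow from Theorem \ref{th:transfer}, whose proof is completed in Section \ref{sec:diff}.

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:systems}]
We check \eqref{eq:H} for $q=m/s$. Note that $\theta q=1+\frac1s<2$. For $p$-harmonic $v$ we have $|\nabla v|^{\tau/2-1}\nabla v\in W^{1,2}_\loc$ whenever $\tau\ge2$ and $\tau>\tau_0$, where
\begin{itemize}
\item $\tau_0=0$ if $n\le3$ and $N=1$, by Lemma \ref{lem:3D} and the boundedness of $\nabla v$,
\item $\tau_0=\frac{n-1}nm$ for all $n,N$, by Lemma \ref{lem:weighted},
\item $\tau_0=\frac{n-2}{n-1}m$ if $N=1$, by \cite[Th.~1.1]{Sar}.
\end{itemize}
In each case the assumption on $s$ ensures that $\theta\tau_0<2$. If $\theta=1$, take $\tau=2$. If $\theta<1$, take $\tau$ with $\max(2,q,\tau_0)<\tau<2/\theta$. Then $\nabla v$ is a $\frac2\tau$-H\"older function of a $W^{1,2}_\loc$ field, so $\nabla v\in\cN_\loc^{2/\tau,\tau}$ by \cite[Lemma 5.1]{Mis}. This space is contained in $W_\loc^{\theta,q}$.
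\end{proof}

Hypothesis \eqref{eq:H} will be used only through the next lemma.

\begin{lem}\label{lem:cover}
Let $v$ be $p$-harmonic with $\nabla v\in W^{\theta,q}_\loc$, and let $Z$ be a compact set of its critical points. Then
\[
\sum_P\delta^{n-\theta q}\sup_{P^*}|\nabla v|^q\longrightarrow0\qquad\text{as }\delta\to0,
\]
where $P$ runs over those cubes of a grid of side $\delta$ for which $\overline{P^*}$ meets $Z$.
\end{lem}

\begin{proof}
Fix such a cube and a point $z\in\overline{P^*}\cap Z$. Let $\xi=(\nabla v)_{5P}$ and $\omega=(|\nabla v-\xi|)_{5P}$. By \eqref{eq:holder} and scaling, $|\nabla v|\le C(|\xi|+\omega)$ on $4P$, and $|\nabla v|\le C\varepsilon^\alpha(|\xi|+\omega)$ on $\B(z,\varepsilon\delta)$ for $\varepsilon<\frac12$. Averaging $|\xi|\le|\nabla v|+|\nabla v-\xi|$ over this ball gives
\[
|\xi|\le C\varepsilon^\alpha(|\xi|+\omega)+C\varepsilon^{-n}\omega .
\]
Fixing a small $\varepsilon$, we conclude that $\sup_{P^*}|\nabla v|\le C\omega$.

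The cubes $5P$ have bounded overlap. If $\theta=1$, Poincar\'e's inequality bounds the sum by a multiple of $\int|D^2v|^q$ over the $C\delta$-neighbourhood of $Z$. This tends to zero, since $D^2v=0$ a.e.\ on $Z$. If $\theta<1$, the sum is bounded by a multiple of
\[
\iint_{|x-y|\le C\delta}\frac{|\nabla v(x)-\nabla v(y)|^q}{|x-y|^{n+\theta q}}\,dx\,dy,
\]
with $x,y$ in a fixed compact neighbourhood of $Z$. This also tends to zero.
\end{proof}

\section{A priori estimates}

Let $u$ solve \eqref{eq:main} in $Q^*$, and let $\ell=\ell(Q)$. We measure the solution and the source by
\[
a(Q)=\sup_{Q^*}|\nabla u|,\qquad b(Q)=\big(\ell\,\|f\|_Q\big)^{1/m},\qquad M(Q)=\max\big(a(Q),b(Q)\big),
\]
and we assume that these numbers are finite. For $L>0$ the functions
\begin{equation}\label{eq:scaling}
(\ell L)^{-1}u(x_0+\ell x),\qquad \ell L^{-m}f(x_0+\ell x)
\end{equation}
again solve \eqref{eq:main}. This change turns $Q$ into a unit cube and divides $a,b,M$ by $L$.

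\begin{lem}\label{lem:level}
If $\ell(Q)=1$ and $M(Q)\le1$, then for every $t>0$
\[
\int_{A_t}|D^2u|^2\le Ct^{2-m},\qquad\text{where }A_t=2Q\cap\{t\le|\nabla u|\le4t\}.
\]
\end{lem}

\begin{proof}
The flux $S_i=\lambda^{p-2}u_{x_i}$ lies in $W^{1,2}_\loc(U)$. So the differentiated system
\[
\int\sum_i\langle\partial_jS_i,\partial_i\varphi\rangle=-\int\langle f_{x_j},\varphi\rangle
\]
holds for bounded $\varphi\in W^{1,2}$ with compact support in $U$. Take $\eta\in C_c^\infty(Q^*)$ with $0\le\eta\le1$ and $\eta=1$ on $2Q$. Insert $\varphi=\eta^2\psi(\lambda/t)u_{x_j}/\lambda$ and sum over $j$. We have
\begin{align*}
\sum_{i,j}\langle\partial_jS_i,u_{x_ix_j}\rangle&=\lambda^{p-2}(|D^2u|^2+\kappa d),\\
\sum_j\langle\partial_jS_i,u_{x_j}\rangle&=\lambda^{p-1}\big((I+\kappa\Gamma)\nabla\lambda\big)_i .
\end{align*}
Let $\mathcal K=|D^2u|^2-d+\kappa(d-d_\Gamma)\ge0$. With $\psi$ and $\psi'$ evaluated at $\lambda/t$, we obtain
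\begin{multline}\label{eq:tested}
\int\eta^2\lambda^{p-3}\Big(\psi\,\mathcal K+\frac\lambda t\psi'\,(d+\kappa d_\Gamma)\Big)\\
=-\int\psi\lambda^{p-2}\langle(I+\kappa\Gamma)\nabla\lambda,\nabla\eta^2\rangle-\int\eta^2\psi\,\frac{\langle\nabla f,\nabla u\rangle}\lambda .
\end{multline}
The last integral is bounded by $\|\nabla f\|_{L^1(Q^*)}\le C$. In the other one we write
\[
I+\kappa\Gamma=mI-\kappa(I-\Gamma).
\]
The first part contributes $m\int\Psi(\lambda)\Delta\eta^2\le C$, where $\Psi(\lambda)=\int_0^\lambda\psi(y/t)y^{p-2}\,dy\le1$. Since $|(I-\Gamma)\nabla\lambda|^2\le d-d_\Gamma$, the second part contributes at most
\[
\frac12\int\eta^2\lambda^{p-3}\psi\,\mathcal K+2\kappa\int\lambda^{p-1}|\nabla\eta|^2 .
\]
So the left-hand side of \eqref{eq:tested} is bounded independently of $t$. Its integrand is nonnegative. On $A_t$ it is at least $c\,t^{p-3}|D^2u|^2$, because $\psi,\psi'\ge c$ on $[1,4]$.
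\end{proof}

\begin{df}
Let $\gamma\in(0,\frac12)$. The cube $Q$ is \emph{$\gamma$-regular} if
\[
\inf_{Q^*}|\nabla u|\ge\gamma M(Q)\qquad\text{or}\qquad\inf_{Q^*}\,(\ell|f|)^{1/m}\ge\gamma M(Q).
\]
\end{df}

\begin{lem}\label{lem:regular}
Let $Q$ be $\gamma$-regular and $1\le q\le m/s$. Then, with $C$ depending also on $\gamma$,
\begin{enumerate}[(a)]
\item $|\{x\in Q\cap U:|D^2u|>y\}|\le Cy^{-m'}M(Q)^{m'}\ell^{n-m'}$ for all $y>0$,
\item if $\theta<1$, then $\int_Q|\tau_h\nabla u|^q\le CM(Q)^q\ell^{n-\theta q}|h|^{\theta q}$ for $|h|\le\ell/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $M(Q)=0$ is trivial, so by \eqref{eq:scaling} we may assume that $\ell=M(Q)=1$. We first note that
\[
|A_t|\le Ct^m .
\]
If $|\nabla u|\ge\gamma$ on $Q^*$, this holds because $A_t$ is empty for $4t<\gamma$. Otherwise $\gamma^m\le|f|\le Ct^{m-1}|D^2u|$ a.e.\ on $A_t$, and Lemma \ref{lem:level} gives $|A_t|\le Ct^{2m-2}t^{2-m}$.

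In the sums below, $t$ runs over the integer powers of $2$. Since $m>2$, the measure in (a) is at most
\[
C\sum_t\min\big(t^m,\ y^{-2}t^{2-m}\big)\le Cy^{-m'} .
\]

By H\"older's inequality it suffices to prove (b) for $q=m/s$. Then $m'<q<m$. Choose a nonnegative $\chi\in C_c^\infty((1,4))$ with $\sum_t\chi(\cdot/t)=1$ on $(0,\infty)$, and decompose
\[
\nabla u=\sum_tV_t,\qquad V_t=\chi(\lambda/t)\nabla u .
\]
On $2Q$ we have $|V_t|\le4t\mathbf 1_{A_t}$ and $|\nabla V_t|\le C|D^2u|\mathbf 1_{A_t}$. Let $\bar q=\min(q,2)$. Lemma \ref{lem:level} and H\"older's inequality give $\int_{2Q}|\nabla V_t|^{\bar q}\le Ct^{m+\bar q-m\bar q}$. Hence
\[
\int_Q|\tau_hV_t|^q\le Ct^{q+m}\min\big(1,\ |h|t^{-m}\big)^{\bar q}.
\]
The inequalities $m'<q<m$ imply $m\bar q>q+m$. So these bounds decrease geometrically on both sides of $t=|h|^{1/m}$. Adding their $q$-th roots gives $\|\tau_h\nabla u\|_{L^q(Q)}\le C|h|^{\frac1m+\frac1q}=C|h|^\theta$.
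\end{proof}

\section{Decay on irregular cubes}

From now on $1\le q\le m/s$ and \eqref{eq:H} is assumed. In view of Lemma \ref{lem:regular}, we assign to each cube the weight
\[
W(Q)=\big(a(Q)^q+\Lambda\,b(Q)^q\big)\,\ell(Q)^{n-\theta q}.
\]
The constant $\Lambda$ is fixed in the next lemma, which is the central step of the proof.

\begin{lem}[decay lemma]\label{lem:decay}
There are constants $\Lambda,D,J\ge1$ and $\gamma\in(0,\frac12)$ with the following property. If
\begin{equation}\label{eq:near-poly}
D\,\ell(Q)E(Q)\le M(Q)^m,
\end{equation}
then for some $1\le j\le J$ the cubes of $\cD_j(Q)$ that are not $\gamma$-regular have total weight at most $\frac12W(Q)$.
\end{lem}

We first treat the two parts of the weight separately.

\begin{lem}\label{lem:a}
For every $j_0\ge1$ there are $J\ge j_0$ and $\varepsilon\in(0,1)$ with the following property. If $b(Q)\le\varepsilon a(Q)$, then for some $j_0\le j\le J$ the family
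\[
\cA=\Big\{P\in\cD_j(Q):\ \inf_{P^*}|\nabla u|<\varepsilon a(Q)\Big\}
\]
satisfies $\sum_{P\in\cA}a(P)^q\,2^{-j(n-\theta q)}\le\frac14a(Q)^q$.
\end{lem}

\begin{proof}
Suppose that the claim fails with $J=i$ and $\varepsilon=1/i$ for all large $i$. After scaling, the counterexamples $u_i$ are defined on $Q^*$ for a fixed unit cube $Q$, with $\sup|\nabla u_i|=1$ and $\sup|f_i|\to0$. By \eqref{eq:holder}, after subtracting constants, a subsequence converges in $C^1_\loc(Q^*)$ to a $p$-harmonic map $v$.

Let $Z=\overline{2Q}\cap\{\nabla v=0\}$. By Lemma \ref{lem:cover} we can fix $j\ge j_0$ such that the sum appearing there, with $\delta=2^{-j}$, is less than $\frac14$. For $P\in\cD_j(Q)$ we have $\overline{P^*}\subseteq\overline{2Q}$, so $\nabla u_i\to\nabla v$ uniformly on $P^*$. For large $i$, every cube $P$ in the family $\cA$ of $u_i$ therefore has $\overline{P^*}\cap Z\ne\emptyset$. So $u_i$ satisfies the claim with this $j$, a contradiction.
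\end{proof}

\begin{lem}\label{lem:b}
There are $C_0\ge1$ and numbers $\varepsilon_j>0$ with the following property. If $j\ge1$, $\delta=2^{-j}$ and $E(Q)\le\varepsilon_j\|f\|_Q$, then there is a family $\cB\subseteq\cD_j(Q)$ of at most $C_0\delta^{1-n}$ cubes such that
\begin{alignat*}{2}
\|f\|_P&\le C_0\delta\|f\|_Q&&\qquad\text{for }P\in\cB,\\
\inf_{P^*}|f|&\ge\varepsilon_j\|f\|_Q&&\qquad\text{for }P\in\cD_j(Q)\setminus\cB .
\end{alignat*}
\end{lem}

\begin{proof}
We may assume that $\ell(Q)=\|f\|_Q=1$. Let $\pi$ be a polynomial of degree at most $k$ with $\|f-\pi\|_Q\le\varepsilon_j\le\frac12$, so that $\frac12\le\|\pi\|_Q\le2$. Define
\[
\cB=\Big\{P\in\cD_j(Q):\ \sup_{P^*}|\pi|>3\inf_{P^*}|\pi|\Big\}.
\]

If $\varphi\ne0$ is a polynomial of one variable of degree at most $k$, then $|\varphi'/\varphi|$ is at most $k$ divided by the distance to the nearest complex root. So $\{5n\delta|\varphi'|>|\varphi|\}$ has length at most $C\delta$. Apply this on lines parallel to the axes, to each component of $\pi$ and to all its partial derivatives. Outside a set $F\subseteq Q$ of measure at most $C\delta$ we obtain
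\[
|\partial^\sigma\pi(x)|\le(5n\delta)^{-|\sigma|}|\pi(x)|\qquad\text{for all multi-indices }\sigma .
\]
If $x\in P\setminus F$ and $y\in P^*$, Taylor's formula then gives
\[
|\pi(y)-\pi(x)|\le(e^{2/5}-1)|\pi(x)|\le\tfrac12|\pi(x)|,
\]
so $P\notin\cB$. Thus the cubes of $\cB$ lie in $F$, and there are at most $C\delta^{1-n}$ of them.

All norms on polynomials of degree at most $k$ are equivalent, so $|\nabla\pi|\le C$ on $Q^*$. For $P\in\cB$ we get $\sup_{P^*}|\pi|\le\frac32\operatorname{osc}_{P^*}|\pi|\le C\delta$, and hence $\|\pi\|_P\le C\delta$. For $P\notin\cB$ we get $\inf_{P^*}|\pi|\ge\frac13\sup_{P^*}|\pi|\ge c_j$, with $c_j>0$ independent of $\pi$. Since $\|f-\pi\|_P\le\delta^{1-n}\varepsilon_j$, the choice $\varepsilon_j=\min(\delta^n,c_j/2)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Choose $j_0\ge1$ with $C_0^{1+q/m}2^{-j_0q/m}\le\frac14$. Take $J$ and $\varepsilon$ from Lemma \ref{lem:a}, and put
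\[
\Lambda=4\cdot2^{j_0\theta q}\varepsilon^{-q}.
\]
Then choose $\varepsilon'\in(0,1)$ with $\Lambda\,2^{J\theta q}(2^{Jn}\varepsilon')^q\le\frac14$. Finally choose $D$ with $D(\varepsilon')^m\varepsilon_j\ge1$ for all $j\le J$.

We may assume that $\ell(Q)=M(Q)=1$. For $P\in\cD_j(Q)$ we have
\begin{equation}\label{eq:children}
a(P)\le a(Q),\qquad b(P)\le2^{jn}b(Q).
\end{equation}
We write $\delta=2^{-j}$ for the $j$ selected below.

\emph{The gradient.} If $b(Q)\le\varepsilon a(Q)$, then $a(Q)=1$, and we take $j$ and $\cA$ from Lemma \ref{lem:a}. Otherwise we take $j=j_0$ and $\cA=\cD_j(Q)$, and note that $2^{j_0\theta q}a(Q)^q\le\frac14\Lambda b(Q)^q$. In both cases
\begin{equation}\label{eq:step-a}
\sum_{P\in\cA}a(P)^q\delta^{n-\theta q}\le\tfrac14W(Q),\qquad\inf_{P^*}|\nabla u|\ge\varepsilon\quad\text{for }P\notin\cA .
\end{equation}

\emph{The source.} For the same $j$ we find $\cB\subseteq\cD_j(Q)$ such that
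\begin{equation}\label{eq:step-b}
\Lambda\sum_{P\in\cB}b(P)^q\delta^{n-\theta q}\le\tfrac14W(Q),\qquad\inf_{P^*}|f|\ge\varepsilon_j(\varepsilon')^m\quad\text{for }P\notin\cB .
\end{equation}
If $b(Q)\le\varepsilon'$, then $\cB=\cD_j(Q)$ works, by \eqref{eq:children} and because $W(Q)\ge1$. Otherwise \eqref{eq:near-poly} gives $E(Q)\le D^{-1}\le\varepsilon_j\|f\|_Q$, and we take $\cB$ from Lemma \ref{lem:b}. Then
\begin{align*}
\sum_{P\in\cB}b(P)^q\delta^{n-\theta q}&\le C_0\delta^{1-n}\,(C_0\delta^2)^{q/m}\,\delta^{n-\theta q}\,b(Q)^q\\
&=C_0^{1+q/m}\,\delta^{q/m}\,\delta^{1-sq/m}\,b(Q)^q\le\tfrac14b(Q)^q ,
\end{align*}
where we used $q\le m/s$ and $j\ge j_0$.

By \eqref{eq:children}, $M(P)\le2^{Jn}$. So if $\gamma$ is small enough, every $P\in\cD_j(Q)$ outside $\cA\cap\cB$ is $\gamma$-regular. By \eqref{eq:step-a} and \eqref{eq:step-b}, the cubes of $\cA\cap\cB$ have total weight at most $\frac12W(Q)$.
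\end{proof}

The lemma remains true if $D$ is increased. Below, regular means $\gamma$-regular for this $\gamma$.

\section{Fractional and full differentiability}\label{sec:diff}

To prove Theorem \ref{th:transfer}, cover $\overline{\Omega'}$ by finitely many cubes $Q_0$ with $4Q_0\Subset\Omega$ and treat them one at a time. Apply \eqref{eq:scaling} with $L$ equal to the quantity \eqref{eq:bound} for a large $C$. By \eqref{eq:holder} and \eqref{eq:BH} we may then assume that $\ell(Q_0)=1$, $M(Q_0)\le1$ and
\[
E(Q)\le\ell(Q)^sG(Q)\qquad\text{for all dyadic subcubes $Q$ of $Q_0$},
\]
with $G$ defined as follows. If $r=\infty$, then $G\equiv1$. If $r<\infty$, then
\[
G(Q)=\max\Big(1,\ \max_{Q\subseteq Q'\subseteq Q_0}(g)_{(Q')^*}^{1/r}\Big),\qquad\int_{Q_0^*}g\le1 ,
\]
where $Q'$ is dyadic. Here $g$ is a constant multiple of $|D^sf|^r$ if $s$ is an integer, and otherwise of
\[
\int_{Q_0^*}\frac{|D^kf(x)-D^kf(y)|^r}{|x-y|^{n+(s-k)r}}\,dy .
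\]

The function $G$ does not decrease when we pass to a subcube, and $G(Q)\le\ell(Q)^{-n/r}$. For $i\ge0$ let $O_i$ be the union of the cubes $7Q$ with $G(Q)\ge2^i$. If $i\ge1$, then $O_i$ is empty for $r=\infty$, while for $r<\infty$ the Hardy--Littlewood maximal function of $g\mathbf 1_{Q_0^*}$ is at least $c\,2^{ir}$ on $O_i$. Hence $|O_i|\le C2^{-i}$. Since $q/m\le1/s<1$, it follows that
\begin{equation}\label{eq:Oi}
\sum_{i\ge0}2^{iq/m}|O_i|\le C .
\end{equation}

Call a dyadic cube \emph{flat} if
\[
M(Q)^m\le D\,\ell(Q)^{1+s}G(Q).
\]
A cube that is not flat satisfies \eqref{eq:near-poly}. We build a tree $\cT$ of dyadic cubes, starting from $Q_0$, by three rules:
\begin{itemize}
\item a regular cube has no successors and is called a \emph{leaf},
\item the successors of an irregular flat cube $Q$ are the cubes of $\cD_1(Q)$,
\item the successors of any other cube $Q$ are the cubes of $\cD_j(Q)$, with $j$ given by Lemma \ref{lem:decay}.
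\end{itemize}

\begin{lem}\label{lem:tree}
The leaves cover $Q_0\cap U$. Moreover, every family of pairwise disjoint cubes of $\cT$ has total weight at most $C$.
\end{lem}

\begin{proof}
By the equivalence of norms on polynomials,
\[
\|f\|_Q\le C\big(\sup_{Q^*}|f|+E(Q)\big)\le C\big(1+\ell(Q)^{s-n/r}\big)\le C .
\]
So $b(Q)\to0$ as $\ell(Q)\to0$. Since $\nabla u$ is continuous, all sufficiently small cubes containing a given point of $U$ are regular. This proves the first claim.

\emph{Flat cubes.} A flat cube satisfies $W(Q)\le CG(Q)^{q/m}|Q|$. Given a disjoint family of flat cubes, group them by the integer $i$ with $2^i\le G(Q)<2^{i+1}$. The $i$-th group lies in $O_i$, so the total weight is bounded by \eqref{eq:Oi}.

\emph{Reduction to roots.} We show that all non-flat cubes of $\cT$ together have bounded weight. Call such a cube a \emph{root} if its predecessor is flat. Every non-flat cube of $\cT$ is reached from some $R$, which is a root or $Q_0$, by subdividing irregular non-flat cubes only. By Lemma \ref{lem:decay}, the irregular cubes reached from $R$ in $l$ such steps have total weight at most $2^{-l}W(R)$. By \eqref{eq:children}, all successors of a cube $Q$ have total weight at most $CW(Q)$. So all the cubes reached from $R$ weigh at most $CW(R)$. As $W(Q_0)\le C$, it remains to sum $W(R)$ over the roots.

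\emph{Packing of the roots.} Let $R$ be a root of side $\ell$, let $\widehat R$ be its dyadic parent, and put $y=(\ell^{1+s}G(R))^{1/m}$. Since $\widehat R$ is flat and $R$ is not,
\begin{equation}\label{eq:root}
D^{1/m}y<M(R)\le CM(\widehat R)\le Cy .
\end{equation}
In particular $W(R)\le CG(R)^{q/m}|R|$. We claim that there is a ball $B_R\subseteq7R$ of radius $c\ell$ on which
\begin{equation}\label{eq:ball}
\tfrac12y\le|\nabla u|\le Cy\qquad\text{or}\qquad\ell^sG(R)\le|f|\le C\ell^sG(R).
\end{equation}
Suppose first that $M(R)=a(R)$, and pick $x\in R^*$ with $|\nabla u(x)|>y$. The ball $\B(x,\ell)$ lies in $\widehat R^*$. By \eqref{eq:holder} and \eqref{eq:root}, the $C^{0,\alpha}$ seminorm of $\nabla u$ on $\B(x,\ell/2)$ is at most $C\ell^{-\alpha}y$. So the first alternative holds on $\B(x,c\ell)$.

Suppose next that $M(R)=b(R)$, and let $\pi$ attain the minimum in $E(R)$. Then $\|\pi\|_R\ge(D-1)\ell^sG(R)$. There is $c_1=c_1(n,N,k)>0$ such that $|\pi|\ge c_1\|\pi\|_R$ on some ball of radius $c_1\ell$ in $R^*$. We may assume from the start that $D\ge1+2/c_1$. As $|f-\pi|\le\ell^sG(R)$, the second alternative holds on that ball. This proves the claim.

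Now fix $i$ and consider only the roots with $2^i\le G(R)<2^{i+1}$. If $x\in B_R$, then by \eqref{eq:ball} the side $\ell(R)$ is comparable to one of the two numbers
\[
\big(2^{-i}|\nabla u(x)|^m\big)^{\frac1{1+s}},\qquad\big(2^{-i}|f(x)|\big)^{\frac1s}.
\]
So for a given $x$ only boundedly many dyadic sides can occur. For each side, only boundedly many cubes satisfy $x\in7R$. Thus the balls $B_R$ have bounded overlap. They lie in $O_i$, and therefore $\sum|R|\le C|O_i|$. By \eqref{eq:Oi}, the total weight of all roots is at most $C\sum_i2^{iq/m}|O_i|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
Let $\theta=1$. If $q=m'$, Lemma \ref{lem:regular}a shows that each leaf $Q$ satisfies
\[
y^q\,|\{x\in Q\cap U:|D^2u|>y\}|\le CW(Q)\qquad\text{for all }y>0 .
\]
If $q<m'$, the same lemma gives $\int_{Q\cap U}|D^2u|^q\le CW(Q)$. The leaves are disjoint, so by Lemma \ref{lem:tree} we can add these inequalities. This bounds $D^2u$ in $L^{q,\infty}(Q_0\cap U)$ or in $L^q(Q_0\cap U)$, respectively. In particular $D^2u\,\mathbf 1_U$ is locally integrable in $\Omega$. By Lemma \ref{lem:zero} it is the weak Hessian of $u$.

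Let $\theta<1$. Since $\nabla u$ is locally bounded, it suffices to consider $h\ne0$ with $\ell_h:=2^{J+1}|h|\le1$. Cut the tree at the scale $\ell_h$. That is, take the leaves of side at least $\ell_h$, together with those cubes of $\cT$ of side less than $\ell_h$ whose predecessor has side at least $\ell_h$. These cubes partition $Q_0$, and all have side at least $2|h|$. Each of them satisfies
\[
\int_Q|\tau_h\nabla u|^q\le CW(Q)|h|^{\theta q}.
\]
For the first kind this is Lemma \ref{lem:regular}b. For the second kind the integral is at most $2^qa(Q)^q\ell(Q)^n$, and $\ell(Q)\le C|h|$. Summing with Lemma \ref{lem:tree}, we get $\int_{Q_0}|\tau_h\nabla u|^q\le C|h|^{\theta q}$.

In both cases the bound \eqref{eq:bound} follows by undoing the normalization.
\end{proof}

\section{Estimates up to the boundary}

\begin{proof}[Proof of Theorem \ref{th:global}]
We take $s=p-2$, $\theta=1$, $q=m'$ and $r=\infty$. Then \eqref{eq:H} holds by Lemma \ref{lem:3D}. By Lieberman's theorem \cite{Lie}, $u\in C^{1,\alpha}(\overline\Omega)$. In both cases $f\in C^{1,\beta}(\overline\Omega)$ for some $\beta>0$. So by Schauder theory $u$ is $C^3$ up to the boundary on $\{x\in\overline\Omega:\nabla u(x)\ne0\}$. In case (a) we extend $f$ to a function in $W^{s,\infty}(\R^n)$, and in case (b) we extend it by zero.

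We now consider only cubes of side at most $1$ that meet $\Omega$. All suprema, infima and integrals involving $u$ are restricted to $\Omega$. The quantities involving only $f$ keep their meaning, so Lemma \ref{lem:b} is unchanged. After the scaling \eqref{eq:scaling} the domains are uniformly smooth. The equation was used in three places, which we check in turn.

\emph{The H\"older estimate.} If $\ell(Q)=1$ and $M(Q)\le1$ after scaling, then \eqref{eq:holder} and the local boundary estimate of \cite{Lie} bound $\nabla u$ in $C^{0,\alpha}(F\cap\overline\Omega)$ for each compact $F\subset Q^*$. The same holds with balls in place of cubes. This gives the first alternative in \eqref{eq:ball} on $B_R\cap\Omega$. That set has measure at least $c|R|$, because the centre of $B_R$ lies in $\Omega$. This is all that the packing argument needs.

\emph{Lemmas \ref{lem:level} and \ref{lem:regular}a.} Let $\mathbf n$ be the outer normal. Integration by parts adds to \eqref{eq:tested} the term
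\[
\int_{\partial\Omega}\eta^2\psi\,\lambda^{p-2}\langle(I+\kappa\Gamma)\nabla\lambda,\mathbf n\rangle .
\]
At boundary points with $\lambda>0$ we have $\nu:=\nabla u/\lambda=\pm\mathbf n$ and $\Gamma=\nu\otimes\nu$. So the integrand equals $\pm\eta^2\psi\,\partial_\nu\lambda^m$. The equation gives $\partial_\nu\lambda^m=f-\lambda^m\dv\nu$, and $\dv\nu$ is, up to sign, the mean curvature of $\partial\Omega$. Hence the new term is bounded. So is the boundary term that arises when $\langle\nabla\Psi(\lambda),\nabla\eta^2\rangle$ is integrated by parts. Thus Lemma \ref{lem:level} holds, and Lemma \ref{lem:regular}a follows from it as before.

\emph{Lemma \ref{lem:a}.} We add the assumption that the original cube has side at most $\varepsilon$. In the compactness argument the rescaled domains $\Omega_i$ then converge, along a subsequence, to a set $H$ that is a half-space or $\R^n$. On each compact subset of $Q^*$ we extend the gradients $\nabla u_i$ with bounded H\"older norms and pass to a uniform limit. On $\overline H\cap Q^*$ this limit is the gradient of a function $v$, which is $p$-harmonic in $H\cap Q^*$ and vanishes on $\partial H\cap Q^*$.

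By odd reflection, $v$ extends to a $p$-harmonic function in a neighbourhood of $\overline H\cap\overline{2Q}$. Apply Lemma \ref{lem:cover} with $Z=\overline H\cap\overline{2Q}\cap\{\nabla v=0\}$ and fix $j$ as before. If a cube $P\in\cD_j(Q)$ belongs to the family $\cA$ of $u_i$ for infinitely many $i$, then $\overline{P^*}$ meets $Z$. Moreover
\[
\limsup_{i\to\infty}\ \sup_{P^*\cap\Omega_i}|\nabla u_i|\le\sup_{P^*}|\nabla v| .
\]
This gives the same contradiction.

So Lemma \ref{lem:decay} holds for all sufficiently small cubes that meet $\Omega$, with constants depending on $\Omega$. Cover $\Omega$ by finitely many such cubes $Q_0$. In case (a), Section \ref{sec:diff} now applies with $G\equiv1$ and gives the claim.

In case (b) we have $|\nabla f|\le C|f|^{1-1/m}|\nabla u|\mathbf 1_\Omega$, where $C$ now depends also on $\mu,\sigma$ and $\sup|u|$. Comparing $f$ with a constant, we get
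\[
\ell E(Q)\le C\ell^2\big(b(Q)^m/\ell\big)^{1-1/m}a(Q)\le C\ell^{1+1/m}M(Q)^m .
\]
So if the cubes $Q_0$ are small enough, \eqref{eq:near-poly} holds for all their dyadic subcubes. We then subdivide every irregular cube according to Lemma \ref{lem:decay}. By geometric decay the leaves have total weight at most $CW(Q_0)$. They cover $Q_0\cap U$, since $f$ is Lipschitz and hence $b(Q)\to0$ as $\ell(Q)\to0$. Lemmas \ref{lem:regular}a and \ref{lem:zero} complete the proof.
\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

Both examples depend on one variable, so they apply in every dimension.

\emph{The integrability.} The function $u=\frac1{p'}|x_1|^{p'}$, used for the same purpose in \cite[Section 6]{Mis}, solves \eqref{eq:main} with $f=1$. Its derivative is $|x_1|^{1/m}\operatorname{sgn}x_1$. Integrating over the strip $|x_1|<|h|$, we find for small $h$ parallel to the first axis that
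\[
\|\tau_h\nabla u\|_{L^q(\B_1)}\ge c|h|^{\frac1m+\frac1q}.
\]
The exponents in Theorem \ref{th:main}a satisfy $\theta=\frac1m+\frac1q$, so neither can be raised while the other is kept. Moreover $|D^2u|=\frac1m|x_1|^{-1/m'}$ does not belong to $L^{m'}_\loc$.

\emph{The smoothness of the source.} We use a sum of small bumps; examples of this type appear in \cite{GhiGob,Wei}. Take a nonnegative $\varphi\in C_c^\infty((0,\frac12))$, not identically zero, and extend it with period $1$. For $j\ge10$ let $I_j$ be the union of the dyadic intervals of length $2^{-j}$ contained in $(\frac1{j+1},\frac1j)$. Then $|I_j|\ge\frac12j^{-2}$. Put
\[
F(t)=\sum_{j\ge10}j^{3m}\,2^{-j(1+s)}\varphi(2^jt)\,\mathbf 1_{I_j}(t),\qquad u(x)=\int_0^{x_1}F(t)^{1/m}\,dt .
\]
The $j$-th term is smooth, and its norm in $W^{1+\sigma,\infty}$ is at most $Cj^{3m}2^{-j(s-\sigma)}$. So $u$ solves \eqref{eq:main} with $f=F'(x_1)$, and $f\in W^{\sigma,\infty}$ for every $0<\sigma<s$. On the other hand, for $h=2^{-j-1}$ we have
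\[
\int_{I_j}|\tau_hF^{1/m}|\ge c\,j^3\,2^{-j\theta}|I_j|\ge c\,j\,h^\theta .
\]
Hence $\nabla u\notin\cN^{\theta,1}_\loc(\R^n)$. For $s=p-2$ this is a solution whose source has any number of derivatives below $p-2$, and whose gradient is not locally of bounded variation.

\end{document}
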